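\documentclass[twoside,11pt]{amsart}
\usepackage{amsmath,amssymb,times}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\p}{\mathfrak{p}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}

\title[Linear lower bounds for the gonality in characteristic $p$]
{Linear lower bounds for the gonality of modular and Shimura curves; the case of characteristic $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Poonen has suggested that a modular curve of index $D$ over an algebraically closed field of characteristic $p$ has gonality at least $cD$, for an absolute constant $c>0$. We prove this up to a logarithm of the characteristic: the gonality is at least $D/(72\log_2 p)$. We obtain the corresponding bound for Shimura curves at good primes with completion $\Q_p$, uniformly in the totally real field, the discriminant and the level. The proof rests on two facts. The products of about $\log_2 p$ suitable Hecke translates of a separable function span a positive proportion of the function field over its $p$-th powers, and the supersingular points prevent a linear series of small degree from doing so. We are not able to remove the logarithm.
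\end{abstract}

\maketitle

\section{Introduction}

In \cite{Abramovich,Zograf} it is shown that the gonality of a complex modular curve, that is, the least degree of a non-constant function on it, is at least a constant multiple of its index. The proofs use the first eigenvalue of the Laplacian, as does the far-reaching generalization in \cite{EHK}, and so they say nothing in characteristic $p$. There the gonality can drop. Poonen \cite[\S1]{Poonen} nevertheless expects a linear bound with a constant independent of $p$. For a curve of index $D$ and level prime to $p$ he proves the lower bound
\[
\sqrt{\frac{p-1}{12(p^2+1)}\,D},
\]
by combining Ogg's count of supersingular points \cite{Ogg} with a descent argument of Nguyen and Saito \cite{NS}. This is the best general bound in print that we know of, and it is trivial once $p>D/12$. Igusa curves are treated in \cite{Schweizer}, modular curves of gonality two and three in \cite{DN}, and covers attached to more general Galois representations in \cite{CT}.

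Our purpose here is to prove a bound that is linear in $D$ and loses only a factor $\log p$. The argument does not use cusps, and so it applies to Shimura curves as well. We first fix the curves that we consider.

Let $k$ be an algebraically closed field of characteristic $p>0$. We write $\gamma(X)$ for the gonality of a curve $X$ over $k$. Following \cite{Poonen} we put
\[
S:=\Z_p^\times\times\prod_{\ell\neq p}SL_2(\Z_\ell).
\]
This group acts on the curves $X(p^e;N)$ that parametrize elliptic curves with an Igusa structure of level $p^e$ and a full level $N$ structure of fixed determinant, where $p\nmid N$. For an open subgroup $G$ of $S$ containing $-1$ we write $X_G$ for the corresponding quotient. It has degree $(S:G)$ over the $j$-line.

Let also $F$ be a totally real field and $B$ a quaternion algebra over $F$ that is split at exactly one real place. We fix a prime $\p$ of $F$ with $F_\p=\Q_p$ at which $B$ is split, and we write $\A_f^\p$ for the finite adeles of $F$ away from $\p$. We consider levels $U=GL_2(\Z_p)\times U^\p$, with $U^\p$ open and compact in $(B\otimes\A_f^\p)^\times$. If $U^\p$ is sufficiently small we call $U$ \emph{small}. The Shimura curve of level $U$, compactified if $B=M_2(\Q)$, then has good reduction at $\p$, and we denote by $M_U$ its fibre over $k$. For any other $U$ we put $M_U:=M_{U'}/U$, with $U'$ small and normal in $U$. If $X$ is a connected component of $M_U$, we write $2\pi\chi(X)$ for the hyperbolic area of the corresponding component over $\C$.

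\begin{theorem}\label{maintheorem}
With the notation above the following hold.
\begin{enumerate}
\item For every modular curve $X_G$ over $k$,
\[
\gamma(X_G)\ \geq\ \frac{(S:G)}{72\log_2 p}.
\]
\item For every connected component $X$ of $M_U$,
\[
\gamma(X)\ \geq\ \frac{\chi(X)}{12\log_2 p}.
\]
\end{enumerate}
\end{theorem}

\begin{corollary}\label{corollary}
Let $C$ be a curve over $k$ of gonality $\gamma$, and $E$ an elliptic curve over $k(C)$ with $j(E)\notin k$. The image in $S$ of the Galois representation on the Tate modules of $E$ has index at most $144\gamma\log_2p$. Let $N$ be prime to $p$. If $E$ has a cyclic isogeny of degree $N$ over $k(C)$ then $N\leq72\gamma\log_2p$, and if it has a point of order $N$ over $k(C)$ then $N\leq16\sqrt{\gamma\log_2p}$.
\end{corollary}

{\textbf{Remarks}:}
\begin{enumerate}
\item The theorem falls short of Poonen's expectation by the factor $\log_2p$. It gives a non-trivial bound for all $p<2^{D/72}$, where $D=(S:G)$.

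\item The dependence on the curve cannot be improved. The function $j$ shows that $\gamma(X_G)\leq(S:G)$. If $U$ is small and $X$ has genus $g$, then
\[
\frac{g-1}{6\log_2p}\ \leq\ \gamma(X)\ \leq\ \frac{g+3}{2}.
\]

\item A linear bound with a constant of size $1/p$ already comes out of the first case of the argument of St\"ohr and Voloch \cite{SV}, since that argument does not need the function to be defined over a small field. We claim no novelty for it. The content of the theorem is the passage from $p$ to $\log p$, for which counting points is not enough (see the appendix).

\item The condition $F_\p=\Q_p$ is automatic if $F=\Q$, and for any $F$ it holds for a set of primes of density one.
\end{enumerate}

{\textbf{On the method of proof:}} The function field of a curve has dimension $p$ over its subfield of $p$-th powers. The Wronskian of St\"ohr and Voloch shows that, on our curves, a linear series which spans more than a quarter of this space has degree at least $\chi/12$. No loss in $p$ occurs at this step. Given a function $\phi$, the series spanned by $1,\phi,\ldots,\phi^{\lceil p/4\rceil}$ is of this kind, but its degree is about $p/4$ times that of $\phi$. We use instead the $2^r$ square-free products of $r$ Hecke translates of $\phi$. They live on a curve of much higher level. This does no harm, because the ratio of the degree of a function to $\chi$ does not depend on the level, and so the cost is only a factor $r$.

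What has to be proved is that many of these products are independent over the $p$-th powers. We expand them in the Serre--Tate parameter up to order $p$. The Hecke correspondences are Zariski dense, so we may move the base point of each factor freely on the Igusa curve, and in particular we may rescale its parameter. The independence of translates expanded in this parameter is a theme of the work of Hida \cite{Hida}, which follows that of Sinnott \cite{Sinnott}. Those results concern whole power series, whereas we need a quantitative statement on the first $p$ coefficients.

\section{The structures carried by the curves $M_U$}

From here to the end of Section 5 the level $U$ is small and $X$ is a connected component of $M_U$. Thus $\chi(X)=2g-2+c$, where $g$ is the genus and $c$ the number of cusps.

{\textbf{The integral models:}} We use the following properties. They can be found in \cite{KM} when $B=M_2(\Q)$, in \cite{Buzzard} for the other algebras over $\Q$, and in \cite[\S\S5, 6, 11]{Carayol} when $F\neq\Q$. For the last one see also \cite{Ihara2} and \cite[\S3]{Poonen}.
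\begin{enumerate}
\item[(i)] The curve $M_U$ is smooth and projective, and is defined over $\F_p$. The maps $M_{U'}\rightarrow M_U$ given by change of level and by translation by elements of $(B\otimes\A_f^\p)^\times$ are finite, \'etale away from the cusps and tame at the cusps.
\item[(ii)] Away from the cusps $M_U$ carries a finite flat group scheme $\mathbf{E}$ of order $p^2$, compatible with these maps. The completed local ring at a non-cuspidal point is the base of the universal equicharacteristic deformation of a $p$-divisible group of dimension $1$ and height $2$, and $\mathbf{E}$ is the $p$-torsion of this deformation. The point is called ordinary or supersingular according to the type of that group.
\item[(iii)] The $p^2$-power Frobenius permutes the supersingular points in the same way as the automorphism of $M_U$ given by a certain central idele.
\end{enumerate}

{\textbf{The differential of Ihara:}} The next lemma recalls a construction that goes back to Ihara \cite{Ihara1}.

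\begin{lemma}\label{differential}
There is a rational section $\eta_X$ of $(\Omega^1_X)^{\otimes(p-1)}$, compatible with the maps in \emph{(i)}, which over a finite separable extension of $k(X)$ has the form $(du/u)^{p-1}$. Its order is $2$ at supersingular points, $0$ at ordinary points and $1-p$ at cusps.
\end{lemma}
\begin{proof}
By (ii) the generic fibre of $\mathbf{E}$ is ordinary. Over a finite separable extension $L$ of $k(X)$ we may therefore write it as an extension of $\Z/p$ by $\mu_p$. The fibre above $1$ is a $\mu_p$-torsor, with a Kummer class $u\in L^\times/L^{\times p}$. Other identifications of the subgroup with $\mu_p$ and of the quotient with $\Z/p$ replace $u$ by $u^a$, with $a\in\F_p^\times$. Hence $(du/u)^{p-1}$ depends only on $\mathbf{E}$. In particular it descends to $k(X)$ and is compatible with the maps in (i).

Suppose that $B=M_2(\Q)$. For the Tate curve we have $u=q$. So $\eta_X$ corresponds under the Kodaira--Spencer isomorphism to the square of the Hasse invariant, and the orders follow from Igusa's theorem that the latter has simple zeros \cite[\S12.4]{KM}. For any other $B$ the completed local rings, together with $\mathbf{E}$, are by (ii) isomorphic to those of a modular curve. The orders are therefore the same.
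\end{proof}

\begin{lemma}\label{frobenius}
The curve $X$ has $(p-1)\chi(X)/2$ supersingular points. There is a purely inseparable $k$-morphism $\Phi:X\rightarrow X$ of degree $p^2$ that fixes each of them.
\end{lemma}
\begin{proof}
The count follows by taking the degree of the divisor of $\eta_X$. We let $\Phi$ be the $p^2$-power Frobenius composed with the inverse of the automorphism in (iii). It fixes the supersingular points. Since $X$ contains at least one of them, it maps $X$ to itself.
\end{proof}

{\textbf{The Hecke correspondences:}} We fix a prime $\mathfrak{l}$ of $F$, not above $p$, at which $B$ is split. For $\beta\in SL_2(F_{\mathfrak{l}})$ there are two maps from $M_{U\cap \beta U\beta^{-1}}$ to $M_U$, the projection and the translation by $\beta$. They have the same effect on connected components, because $\beta$ has reduced norm $1$. So a component $Y$ above $X$ has two maps $\pi_1,\pi_2:Y\rightarrow X$, and we call $(Y,\pi_1,\pi_2)$ a Hecke correspondence of $X$. By (i) and Lemma \ref{differential},
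\begin{equation}\label{hecke}
\deg\pi_1=\deg\pi_2=\chi(Y)/\chi(X),\qquad \pi_1^*\eta_X=\pi_2^*\eta_X .
\end{equation}

\begin{lemma}\label{dense}
The Hecke correspondences have infinitely many distinct images in $X\times X$.
\end{lemma}
\begin{proof}
Let $\mathcal{K}$ be the function field of a component above $X$ of the projective limit of the curves $M_{U'}$. The group $SL_2(F_{\mathfrak{l}})$ acts on $\mathcal{K}$. The action is not trivial, since its open compact subgroups give deck transformations of connected covers of degree greater than one. Each embedding $\beta:k(X)\rightarrow\mathcal{K}$ defines, together with the inclusion, the image of a Hecke correspondence, and a given curve in $X\times X$ arises from only finitely many embeddings.

If the lemma were false, a subgroup of finite index would therefore fix $k(X)$ pointwise. But $SL_2(F_{\mathfrak{l}})$ has no proper subgroup of finite index. It would then act through the profinite group $Aut(\mathcal{K}/k(X))$, and so, for the same reason, trivially.
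\end{proof}

\section{Expansions in the Serre--Tate parameter}

In this section $K$ is a function field in one variable over $k$ and $\theta$ is a non-zero $k$-derivation of $K$. The kernel of $\theta$ is $K^p$. For a subset $V$ of $K$ we write $\rho(V)$ for the dimension of its span over $K^p$.

{\textbf{Wronskians:}} We recall that $v_1,\ldots,v_n\in K$ are linearly independent over $K^p$ if and only if
\[
Wr(v_1,\ldots,v_n):=\det(\theta^{j}v_i)_{1\leq i\leq n,\ 0\leq j<n}\neq0 .
\]
One direction is clear. For the other we may take $n$ minimal such that the determinant vanishes. Then $\sum_ic_i\theta^jv_i=0$ for $j<n$, with $c_i\in K$ and $c_n=1$. Differentiation gives $\sum_{i<n}\theta(c_i)\theta^jv_i=0$ for $j<n-1$, so that $\theta(c_i)=0$ for all $i$. The criterion shows that $\rho$ is unchanged by finite separable extensions of $K$.

We define the expansion of $v\in K$ to be the polynomial
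\[
v(t):=\sum_{j=0}^{p-1}\frac{\theta^jv}{j!}\,t^j .
\]
By the Leibniz rule $v\mapsto v(t)$ is a homomorphism of $K^p$-algebras from $K$ to $K[t]/(t^p)$. If $v_1,\ldots,v_n$ are independent over $K^p$, their expansions form a basis of $K[t]/(t^n)$.

{\textbf{Rational approximation:}} The derivation dual to $du/u$ satisfies $\theta^p=\theta$. This prevents an expansion from being close to a rational function of $t$ of small degree.

\begin{lemma}\label{pade}
Assume that $\theta^p=\theta$. Let $\phi\in K\setminus K^p$ and $1\leq n\leq p/2$. Then the elements $t^i$ and $t^i\phi(t)$, for $0\leq i<n$, form a basis of $K[t]/(t^{2n})$.
\end{lemma}
\begin{proof}
If not, there are $P,Q\in K[t]$ of degree less than $n$, with $Q\neq0$, such that
\begin{equation}\label{approx}
Q\,\phi(t)\equiv P \pmod{t^{2n}}.
\end{equation}
We extend $\theta$ to $K(t)$ by $\theta t=0$, and put $\nabla:=\theta-\partial_t$. The polynomial $\nabla\phi(t)$ is a multiple of $t^{p-1}$, and $p-1\geq2n-1$. So (\ref{approx}) gives
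\[
\nabla(Q)\,\phi(t)\equiv\nabla P\pmod{t^{2n-1}}.
\]
It follows that $Q\nabla P-P\nabla Q$ is divisible by $t^{2n-1}$. Its degree is at most $2n-2$, so it is zero. That is, $\nabla(P/Q)=0$.

The derivations $\theta$ and $\partial_t$ commute, and hence $\nabla^p=\theta^p-\partial_t^p=\theta$. Therefore $P/Q$ is killed by $\theta$, and then also by $\partial_t$. Differentiating (\ref{approx}) with respect to $t$ we find
\[
Q^2\,\partial_t\phi(t)\equiv Q\,\partial_tP-P\,\partial_tQ=0\pmod{t^{2n-1}}.
\]
The constant term of $\partial_t\phi(t)$ is $\theta\phi\neq0$, and $Q^2$ is non-zero of degree at most $2n-2$. This is a contradiction.
\end{proof}

{\textbf{Rescaling the parameter:}} The next lemma bounds a sum of coranks by the degree of a determinant. The same device is used for the subspace designs of Guruswami and Kopparty \cite{GK}.

\begin{lemma}\label{scaling}
Let $W$ be a subspace of $k[t]/(t^{2n})$ that maps isomorphically onto $k[t]/(t^n)$. Let $f$ be such that the elements $t^i$ and $t^if$, for $0\leq i<n$, form a basis of $k[t]/(t^{2n})$. Then every finite subset $H\neq\emptyset$ of $k^\times$ contains an element $a$ with
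\[
\dim\big(W+f(at)W\big)\ \geq\ 2n-\frac{n^2}{|H|}.
\]
\end{lemma}
\begin{proof}
We pick a basis $w_0,\ldots,w_{n-1}$ of $W$ with $w_i\equiv t^i\pmod{t^n}$, and we put $w_{i,\lambda}:=\lambda^{-i}w_i(\lambda t)$. Let $A(\lambda)$ be the square matrix of size $2n$ whose rows are the coefficients of the $w_{i,\lambda}$ and of the $fw_{i,\lambda}$. In both rows of index $i$ the coefficient of $t^j$ vanishes for $j<i$, and for $j\geq i$ it is a polynomial in $\lambda$ of degree at most $j-i$. So $\det A(\lambda)$ is a polynomial of degree at most
\[
\sum_{j=0}^{2n-1}j-2\sum_{i=0}^{n-1}i=n^2 .
\]
It does not vanish at $\lambda=0$, where $w_{i,\lambda}$ becomes $t^i$. At any point the corank of $A$ is at most the order of vanishing of its determinant. Hence $A(a^{-1})$ has corank at most $n^2/|H|$ for some $a\in H$. The substitution $t\mapsto at$ carries the row space of this matrix to $W+f(at)W$.
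\end{proof}

\section{Changing the level: Growth under Hecke translation}

We assume in this section that $p$ is odd, and we put $h:=(p-1)/2$.

{\textbf{The Igusa cover:}} We write $\eta_X=b\,(dz)^{p-1}$, where $z$ is a local parameter at a supersingular point. Let $I$ be the smooth projective curve with function field $K:=k(X)(b^{1/(p-1)})$. On $I$ we have the differential $\omega:=b^{1/(p-1)}dz$, and we define a derivation $\theta$ of $K$ by $dv=\theta(v)\,\omega$.

By Lemma \ref{differential}, after replacing $u$ by a power, we have $\omega=du/u$ in a finite separable extension of $K$. So $\theta u=u$. The derivation $\theta^p-\theta$ kills $u$, and $du\neq0$, whence
\[
\theta^p=\theta .
\]
By Kummer theory the action on $\omega$ identifies the Galois group of $I$ over $X$ with a subgroup $H$ of $\F_p^\times$. Since $b$ has a zero of order $2$, some point has ramification index $h$, and so $|H|\geq h$.

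For $v\in k(X)$ and a point $x\in I(k)$ at which the coefficients of $v(t)$ are regular, we write $v_x(t)\in k[t]$ for the value of $v(t)$ at $x$. As $x'$ runs over the $H$-orbit of $x$, the polynomial $v_{x'}(t)$ runs over the $v_x(at)$ with $a\in H$.

\begin{proposition}[Growth]\label{growth}
Let $v_1,\ldots,v_n\in k(X)$ be linearly independent over $k(X)^p$, where $1\leq n\leq h$, and let $\phi\in k(X)\setminus k(X)^p$. There is a Hecke correspondence $(Y,\pi_1,\pi_2)$ of $X$ such that the set $V$ of the functions
\[
\pi_1^*v_i,\qquad \pi_2^*\phi\cdot\pi_1^*v_i\qquad(1\leq i\leq n)
\]
satisfies $\rho(V)\geq2n-n^2/h$.
\end{proposition}
\begin{proof}
Let $I^0$ be a dense open $H$-stable subset of $I$ on which the coefficients of $\phi(t)$ and of the $v_i(t)$ are regular. For $a\in\F_p^\times$ and $(x,y)\in I^0\times I^0$, let $A_a(x,y)$ be the square matrix whose rows are the coefficients modulo $t^{2n}$ of
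\[
v_{i,x}(t),\qquad \phi_y(at)\,v_{i,x}(t)\qquad(1\leq i\leq n).
\]
Its entries are regular functions on $I^0\times I^0$. Let $Z_a$ be the closed subset on which its rank is less than $2n-n^2/h$.

We claim that $Z_a$ is a proper subset. We pick $x$ at which $Wr(v_1,\ldots,v_n)$ does not vanish. By Lemma \ref{pade} we can pick $y$ such that $f=\phi_y$ satisfies the hypothesis of Lemma \ref{scaling}. We apply that lemma to the span of the $v_{i,x}$ and to the set $aH$. It gives a point $y'$ in the $H$-orbit of $y$ with $(x,y')\notin Z_a$, and this proves the claim.

The surface $I^0\times I^0$ is irreducible. Hence the images of all the $Z_a$ in $X\times X$ lie in a closed subset of dimension at most one. By Lemma \ref{dense} there is a Hecke correspondence $(Y,\pi_1,\pi_2)$ whose image does not lie in this subset.

We extend $\pi_1^*$ and $\pi_2^*$ to embeddings $\iota_1,\iota_2$ of $K$ in a finite separable extension $L$ of $k(Y)$. By (\ref{hecke}) we have $\iota_2\omega=a\,\iota_1\omega$ for some $a\in\F_p^\times$. So the derivation $\theta_L$ of $L$ dual to $\iota_1\omega$ satisfies
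\[
\theta_L\iota_1=\iota_1\theta,\qquad \theta_L\iota_2=a\,\iota_2\theta .
\]
It follows that the expansions with respect to $\theta_L$ of the functions in $V$, taken modulo $t^{2n}$, are the rows of $A_a$ at the $L$-valued point $(\iota_1,\iota_2)$ of $I^0\times I^0$. This point does not lie in $Z_a$. Thus at least $2n-n^2/h$ of the expansions are independent over $L$, and the corresponding functions are independent over $L^p$.
\end{proof}

For a divisor $E$ on a curve we write $\mathcal{L}(E)$ for the space of functions $v$ with $div(v)+E\geq0$, together with $0$.

\begin{corollary}\label{iteration}
Suppose that $X$ has a function of degree $\delta\chi(X)$ that is not a $p$-th power. For every $r\geq0$ there are a component $Y$ of some $M_{U'}$, with $U'$ small, and a divisor $E$ on $Y$, such that
\[
\deg E=r\delta\chi(Y),\qquad \rho(\mathcal{L}(E))\geq h\Big(1-\big(1-\tfrac1h\big)^{2^r}\Big).
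\]
\end{corollary}
\begin{proof}
We argue by induction on $r$, and we show in addition that $Y$ has a function $\phi$ of degree $\delta\chi(Y)$ that is not a $p$-th power. For $r=0$ we take $Y=X$ and $E=0$.

Given $Y$, $E$ and $\phi$, let $n$ be the smaller of $h$ and $\rho(\mathcal{L}(E))$. We apply Proposition \ref{growth} on $Y$ to $\phi$ and to $n$ independent elements of $\mathcal{L}(E)$, and we obtain $(Y',\pi_1,\pi_2)$. We put
\[
E':=\pi_1^*E+\pi_2^*(\phi)_\infty,\qquad \phi':=\pi_1^*\phi,
\]
where $(\phi)_\infty$ is the divisor of poles. By (\ref{hecke}) these have degrees $(r+1)\delta\chi(Y')$ and $\delta\chi(Y')$, and $\phi'$ is not a $p$-th power because $\pi_1$ is separable. The space $\mathcal{L}(E')$ contains the functions of the proposition. Hence
\[
\rho(\mathcal{L}(E'))\geq2n-\frac{n^2}{h}=h\Big(1-\big(1-\tfrac nh\big)^2\Big),
\]
and $0\leq1-n/h\leq(1-1/h)^{2^r}$ by the induction hypothesis.
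\end{proof}

\section{Using the supersingular points}

The following is the inequality of St\"ohr and Voloch \cite{SV} in the form that we need. We give the proof, since our linear series is not assumed to be defined over $\F_{p^2}$.

\begin{proposition}\label{stohrvoloch}
Let $E$ be a divisor on $X$ with $\rho(\mathcal{L}(E))\geq m+1$, where $m\geq1$. Then
\[
\deg E\ \geq\ \frac{m(p-m)}{2(p^2+m)}\,\chi(X).
\]
\end{proposition}
\begin{proof}
We pick $v_0,\ldots,v_m\in\mathcal{L}(E)$ independent over $k(X)^p$, and a function $z$ with $dz\neq0$. With $\partial=d/dz$ and $\Phi$ as in Lemma \ref{frobenius} we put
\[
\Delta:=\det\begin{pmatrix}
\Phi^*v_0&\cdots&\Phi^*v_m\\
v_0&\cdots&v_m\\
\vdots&&\vdots\\
\partial^{m-1}v_0&\cdots&\partial^{m-1}v_m
\end{pmatrix}.
\]
The functions $c_i:=\Phi^*v_i$ are non-zero $p$-th powers, so they are constants for $\partial$. Column operations give
\[
\Delta=c_0\,Wr\Big(v_1-\frac{c_1}{c_0}v_0,\ \ldots,\ v_m-\frac{c_m}{c_0}v_0\Big),
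\]
the Wronskian being taken with respect to $\partial$. Its arguments are independent over $k(X)^p$. Hence $\Delta\neq0$.

We consider the divisor
\[
R:=div\big(\Delta\,(dz)^{m(m-1)/2}\big)+mE+\Phi^*E .
\]
By the chain rule it does not depend on $z$, and it is unchanged by a $k$-linear change of the basis $v_0,\ldots,v_m$. If we replace each $v_i$ by $fv_i$ and $E$ by $E-div(f)$, then $\Delta$ is multiplied by $f^m\Phi^*f$, and $R$ is again unchanged. To compute $R$ at a point $P$ we may therefore assume that $z$ is a local parameter at $P$, and that neither $P$ nor $\Phi(P)$ occurs in $E$. All entries of the matrix are then regular at $P$. So $R$ is effective.

Now let $P$ be supersingular, so that $\Phi(P)=P$. After a change of basis we may also assume that $ord_P(v_i)\geq i$. Then $ord_P(\Phi^*v_i)\geq i$ and $ord_P(\partial^jv_i)\geq i-j$. Every term of the determinant thus has order at least
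\[
\sum_{i=0}^{m}i-\sum_{j=0}^{m-1}j=m .
\]
Taking the degree of $R$ and using Lemma \ref{frobenius} we obtain
\[
\frac{m(p-1)}{2}\,\chi(X)\ \leq\ \frac{m(m-1)}{2}(2g-2)+(m+p^2)\deg E .
\]
The proposition follows, since $2g-2\leq\chi(X)$.
\end{proof}

\section{Level structure at $p$}

It remains to deal with the Igusa structures allowed in the curves $X_G$. Here the ramification is so large that no dependence on $p$ arises; compare \cite{Schweizer} for the case of tame level one.

We fix $N\geq3$ prime to $p$ and write $X_e:=X(p^e;N)$, so that $X_0=X(N)$. Let $\mu_e$ be the degree of $j$ on $X_e$, let $g_e$ be the genus and let $c_e$ be the number of cusps. We use the following facts from \cite[Chapter 12]{KM}. The cover $X_e\rightarrow X_0$ is Galois with group $(\Z/p^e)^\times$. It is totally ramified at the $(p-1)\mu_0/12$ supersingular points and unramified elsewhere. For $e\geq1$ we have
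\begin{equation}\label{igusagenus}
2g_e-2+c_e=p^e\mu_e/12 .
\end{equation}
For a non-constant function $\phi$, the ratio $\deg\phi/\deg j$ does not depend on the curve on which it is computed.

\begin{lemma}\label{igusa}
If $\phi\in k(X_e)$ does not lie in $k(X_0)$, then $\deg\phi/\deg j\geq1/24$.
\end{lemma}
\begin{proof}
We may assume that $e$ is minimal. We put $L:=k(X_{e-1})(\phi)$, $n:=[L:k(X_{e-1})]\geq2$ and $d:=[L:k(\phi)]$. By the Castelnuovo--Severi inequality \cite[\S2]{Poonen} the genus of $L$ is at most $ng_{e-1}+(n-1)(d-1)$. By the Hurwitz formula this says that the different $\mathfrak{D}$ of $L/k(X_{e-1})$ satisfies
\[
\deg\mathfrak{D}\leq2(n-1)d .
\]
If $e=1$ the extension is tame, and $\deg\mathfrak{D}=(n-1)(p-1)\mu_0/12$. Hence $d\geq(p-1)\mu_0/24\geq n\mu_0/24$. If $e\geq2$ then $n=p$ and $L=k(X_e)$, and (\ref{igusagenus}) gives $\deg\mathfrak{D}=(p^e-p^{e-1})\mu_e/12$. Hence $d\geq p^{e-1}\mu_e/24$. In both cases $d\geq[L:k(j)]/24$.
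\end{proof}

\section{Bounds for the gonality}

We now have everything that the main theorem requires, and we begin with its second part.

\begin{proof}[Proof of Theorem \ref{maintheorem}(2)]
Let $U'$ be small and normal in $U$, and let $X'$ be a component of $M_{U'}$ above $X$. Then $X'\rightarrow X$ is the quotient by a finite group. Its degree is at most the corresponding degree over $\C$, which is $\chi(X')/\chi(X)$. So $\gamma(X')/\chi(X')\leq\gamma(X)/\chi(X)$, and we may assume that $U$ is small.

Let $\phi$ be a function on $X$ of degree $\gamma(X)=\delta\chi(X)$. It is not a $p$-th power, because its degree is minimal.

Suppose first that $p\leq19$. We apply Proposition \ref{stohrvoloch} with $E=(\phi)_\infty$ and $m=1$. This gives
\[
\frac1\delta\ \leq\ 2p+2+\frac{4}{p-1}\ \leq\ 12\log_2p .
\]
The last inequality holds at $p=2$ and at $p=19$, and hence between them, since its left side is convex and its right side is concave.

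Suppose now that $p\geq23$. We put $r:=\lfloor\log_2p\rfloor$ and $m:=\lceil p/4\rceil$. Then $2^r>h$, so that $(1-1/h)^{2^r}<\exp(-1)$. The divisor $E$ of Corollary \ref{iteration} therefore satisfies
\[
\rho(\mathcal{L}(E))>0.31\,(p-1)>\frac{p+3}{4}\geq m .
\]
As $p/4\leq m\leq p/2$, we have $m(p-m)\geq3p^2/16$ and $p^2+m\leq9p^2/8$. Proposition \ref{stohrvoloch}, applied on $Y$, now gives
\[
r\delta=\frac{\deg E}{\chi(Y)}\ \geq\ \frac{m(p-m)}{2(p^2+m)}\ \geq\ \frac1{12},
\]
and so $\delta\geq1/(12\log_2p)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{maintheorem}(1)]
Let $\phi$ be a non-constant function on $X_G$. We must show that $\deg\phi/\deg j\geq1/(72\log_2p)$. We regard $\phi$ as a function on some $X(p^e;N)$ with $N\geq3$. If it does not come from $X(N)$ we use Lemma \ref{igusa}. If it does, we use part (2) with $B=M_2(\Q)$, since on $X(N)$ we have $\chi=(\deg j)/6$.
\end{proof}

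\begin{proof}[Proof of Corollary \ref{corollary}]
We follow the last section of \cite{Poonen}. Let $G$ be an open subgroup of $S$ that contains $-1$ and the image of Galois. Then $E$ defines a non-constant map $C\rightarrow X_G$, so that $\gamma(X_G)\leq\gamma$. By the theorem $(S:G)\leq72\gamma\log_2p$. The closed subgroup generated by $-1$ and the image is the intersection of these $G$, and so its index has the same bound. This gives the first claim.

The other two follow because the stabilizer of a cyclic subgroup of order $N$ has index at least $N$, while for $N\geq3$ the stabilizer of a pair $\pm P$ of points of order $N$ has index
\[
\frac{N^2}{2}\prod_{\ell\mid N}(1-\ell^{-2})>\frac{3N^2}{\pi^2},
\]
and $24\pi^2<16^2$.
\end{proof}

\textbf{The logarithm and the remaining primes:} Two questions are left open. The first is whether the factor $\log_2p$ can be removed. Proposition \ref{stohrvoloch} gives an absolute constant only for series of dimension comparable to $p$, and a product of $r$ pencils has dimension at most $2^r$. So a better choice of Hecke translates would not suffice. The second is whether the gonality is at least a constant times $\chi(X)/\log N(\p)$ at good primes with $F_\p\neq\Q_p$. At such primes $\mu_p$ is replaced by the torsion of a Lubin--Tate group, and Lemma \ref{pade} no longer applies.

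\section{Appendix}

We explain by examples what each ingredient contributes.

The supersingular points alone cannot give the theorem. The Hermitian curve $y^p+y=x^{p+1}$ has genus $g=p(p-1)/2$, and its $p^2$-power Frobenius has $p^3+1$ fixed points. This is more than the $(p-1)(g-1)$ fixed points that Lemma \ref{frobenius} provides on a Shimura curve without cusps. Yet the function $x$ has degree only $p=2g/(p-1)$.

The relation $\theta^p=\theta$ cannot be dropped either. For $K=k(x)$ and $\theta=d/dx$ we have $\theta^p=0$, and the expansion of $x$ is $x+t$. However we move and rescale $r$ copies of this expansion, their square-free products are polynomials of degree at most $r$. They span at most $r+1$ dimensions.

Finally, for modular curves the growth found in Section 4 can be seen directly at a cusp. Let $p$ be odd, and let $\phi(z)\in k((z))$ be the expansion in $z=q^{1/N}$ of a function on $X(N)$ that is not a $p$-th power. We write $\phi=\phi_0+\psi$, where $\phi_0$ collects the terms whose exponent is divisible by $p$. Then $\psi$ has an order $s$ that is prime to $p$. The series $\phi(z^{2^i})$, for $0\leq i<r$, are the expansions of translates of $\phi$ by isogenies of $2$-power degree. Over $k((z^p))$ their square-free products have the same span as those of the $\psi(z^{2^i})$, and the latter have orders
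\[
0,\ s,\ 2s,\ \ldots,\ (2^r-1)s .
\]
If $2^r\leq p$ these are distinct modulo $p$, and so all $2^r$ products are independent over the $p$-th powers. Proposition \ref{growth} replaces this computation when there is no cusp.

\end{document}
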